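\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ntn}[thm]{Convention}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
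\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MC}{MC}

\begin{document}
\title{Cuspidal reduction of rigid connections on $\bP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reduction theorem for cohomologically rigid $G$-connections on the projective line, for every reductive group $G$ and arbitrary singularities. It is a substitute for the algorithm of Katz and Arinkin, whose operations do not preserve $G$-structures. The new operation is specialisation. If the local monodromy of an irreducible rigid regular singular connection can be moved at all, then it can be moved until the connection becomes reducible, and the limit is rigid for a smaller group. Together with an irregular counterpart, this reduces every rigid connection to cuspidal ones. These are of two kinds: connections with three regular singularities, finite in number for each group, and connections on $\Gm$ of slope $1/m$, whose prototype is the Frenkel--Gross connection. For regular singular connections with classical structure group, the reduction continues down to rank one. The main tool is a concavity property of degrees of Hodge bundles.
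\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigid connections}
A connection on an open subset of $\bP^1$ is rigid when its behaviour at the punctures leaves no room to deform it. The model is the hypergeometric equation. It has three exponents and no accessory parameter, and it becomes reducible when certain sums of exponents are integers.

The general structure was found by Katz \cite{Ka} for regular singularities and by Arinkin \cite{Ar} for arbitrary ones. Every irreducible rigid connection can be reduced to rank one by twists, M\"obius transformations and Fourier transforms. Much of what is known about rigid $\GL_n$-connections is proved by induction along this algorithm.

\subsection{Rigid $G$-connections}
For a reductive group $G$, a $G$-connection $\nabla$ on $j:U\hookrightarrow\bP^1$ is \emph{cohomologically rigid} if $\rH^1(\bP^1,j_{!*}\ad_\nabla)=0$. Such connections are the main source of explicit examples in the ramified geometric Langlands program. The Fourier transform does not respect tensor products, so the Katz--Arinkin algorithm does not apply to them. To our knowledge, no inductive procedure valid for all $G$ has been available.

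\begin{ntn}
In this paper, rigid always means cohomologically rigid.
\end{ntn}

\subsection{Earlier work}

\subsubsection{Examples}
Frenkel and Gross \cite{FG} found a rigid connection on $\Gm$ of slope $1/h$ for every simple group, where $h$ is the Coxeter number. Yun and Chen \cite{Yu,Ch} generalised it to the $\theta$-connections, which have slope $1/m$. Kamgarpour and Sage \cite{KS} used the Bruhat--Tits building to produce connections of slope $r/h$, and decided which of them are rigid. Their work was extended to isoclinic singularities in \cite{JY,KW}. Each of these papers treats a prescribed shape of formal type.

\subsubsection{Motives}
F\ae rgeman \cite{Fa} showed how geometric Langlands theory yields, for general $G$, one consequence of Katz's algorithm: the motivic origin of rigid local systems with quasi-unipotent local monodromy. His method does not reduce a rigid connection to simpler ones.

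\subsubsection{Decompositions}
For $\GL_n$, Crawley-Boevey \cite{CB} used Kac--Moody root systems to describe the exponents for which an irreducible rigid local system exists. Oshima \cite[Proposition 12.7]{Os} showed that every rigid spectral type of rank greater than one is a sum of two rigid ones. These are the closest precedents for our main step. Both rest on middle convolution.

\subsection{Our goal}
We show that every rigid connection can be reduced to ones of a very restricted form, which we call \emph{cuspidal} by analogy with Harish-Chandra theory.

The central result concerns regular singularities. Let $\nabla$ be irreducible and rigid. Unless all its local monodromies are rigid conjugacy classes in the sense of Lusztig and Spaltenstein, $\nabla$ moves in a family of rigid connections. We prove that \emph{this family always has a reducible limit, and the limit is rigid for its own, smaller, Galois group}. We also prove a counterpart for irregular connections of slope $1/m$ on $\Gm$ (Theorem \ref{t:spec}).

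Combined with three topological operations, this reduces every rigid connection to connections that are either virtually abelian or of one of the following kinds (Theorem \ref{t:main}):
\begin{enumerate}
\item[(I)] three regular singularities, with Lusztig--Spaltenstein rigid local monodromies;
\item[(II)] one regular singularity and one irregular singularity of slope $1/m$, the latter with Lusztig--Spaltenstein rigid formal monodromy.
\end{enumerate}
For each group the first kind is finite in number. The second kind contains the Frenkel--Gross connection, so connections of that shape are the irregular building blocks of the whole theory. For regular singular connections with classical structure group, we eliminate the first kind as well and reach rank one (Theorem \ref{t:classical}).

The proof is Hodge theoretic. If a family had no reducible limit, moving one exponent around a circle would give a closed loop of variations of Hodge structure. We show that the total degree of the Hodge bundles is concave along such a loop, with a strict corner whenever a moving eigenvalue passes through $1$. A periodic function cannot behave in this way.

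\subsubsection{Relationship to Katz's algorithm}
For regular singular $\GL_n$-connections, our procedure reaches rank one without any convolution. On the other hand, specialisation is not an equivalence of categories, and we invert it explicitly only in the simplest case (\S\ref{ss:reverse}). Nor do we list all the cuspidal connections. Our result is therefore a reduction theorem, not an enumeration of rigid connections.

\subsection{Organisation of the paper}
In \S\ref{s:stokes}, we recall spaces of Stokes data and show that our operations preserve rigidity. In \S\ref{s:hodge}, we prove the concavity statement and attach Hodge structures to rigid connections. In \S\ref{s:red}, we state and prove the main theorems, and then discuss classical and exceptional groups.

\section{Stokes data and families of connections}\label{s:stokes}

\subsection{Connections of Lie algebras}
Rigidity depends only on the adjoint connection, and disconnected groups arise in the induction. We therefore use the following setting. Let $\fg$ be a complex semisimple Lie algebra and let $G=\Aut(\fg)^\circ$. Let $S\subset\bP^1$ be finite and nonempty. Unless stated otherwise, a \emph{connection} is an algebraic flat bundle $E$ of Lie algebras on $U=\bP^1-S$ with fibre $\fg$. A connection for a reductive group gives such an $E$ by passing to the derived algebra of its adjoint bundle.

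We call $E$ \emph{irreducible} if it is semisimple and has no nonzero flat section. We call it \emph{large} if its differential Galois group contains $G$. Large connections are irreducible.

At $s\in S$, the connection has an irregular type $Q_s$, which is a Puiseux polar part with values in a Cartan subalgebra. Let $M_s\subset G$ be its centraliser, with Lie algebra $\fm_s$. The formal monodromy $h_s\in\Aut(\fg)$ normalises $M_s$. At a regular singularity, $M_s=G$ and $h_s$ is the ordinary monodromy.

Let $L$ be the local system of flat sections on the real blow-up of $\bP^1$ along $S$. Let $L^{<0}\subset L^{\le0}\subset L$ be the subsheaves of sections with rapid decay and with moderate growth. They compute the de Rham cohomology groups $\rH^*_c(E)$ and $\rH^*(E)$, which are dual to each other \cite{Mal}. The group $\rH^1(\bP^1,j_{!*}E)$ is the image of $\iota$ in the exact sequence
\begin{equation}\label{eq:les}
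\rH^1_c(E)\xrightarrow{\ \iota\ }\rH^1(E)\to\bigoplus_{s}\operatorname{coker}(h_s-1\mid\fm_s)\to\rH^0(E)^*.
\end{equation}
Thus $E$ is rigid if and only if $\iota=0$. This condition makes sense for any flat vector bundle and passes to direct summands. Taking Euler characteristics, as in \cite[Proposition 11]{FG}, gives
\begin{equation}\label{eq:index}
\rk\iota=\sum_s\big(\Irr_s(E)+\dim\fg-\dim\fm_s^{h_s}\big)-2\dim\fg+2\dim\rH^0(E).
\end{equation}

\subsection{Elementary connections}
A connection on $\Gm$ is \emph{pure of slope $r/m$} if it is regular singular at $\infty$ and $Q_0=Xz^{-r/m}$ with $X\ne0$. A connection is \emph{elementary} if it is regular singular, or pure of slope $1/m$ for some $m\geq1$.

We use three operations, defined through the Riemann--Hilbert correspondence. The first two are the decompositions of Stokes data studied by Boalch \cite{Bo}.

\emph{Cutting.} Cut the sphere along a simple closed curve in $U$. On each side, regard the new boundary circle as a regular singularity. This gives two connections.

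\emph{Fission.} Suppose $U=\Gm$, the point $\infty$ is regular singular, and $Q_0$ has leading term $Xz^{-r/m}$. Coarsen the Stokes filtration so that it records only this term. This gives a pure connection $E_+$. The degree zero part of the coarse filtration is a local system $A$ on the circle over $0$, with fibre $\fg^X$. With the Stokes filtration it inherits, $A$ defines a second connection $E_-$ on $\Gm$, regular singular at $\infty$. We keep $E_+$ and the derived algebra of $E_-$.

\emph{Descent.} If $E$ is pure of slope $r/m$, push it forward along $z\mapsto z^r$. The result has fibre $\fg^{\oplus r}$ and is pure of slope $1/m$.

\begin{lem}\label{l:cut}
These operations preserve rigidity. They reduce any connection to finitely many elementary ones, the regular singular ones having at most three singularities.
\end{lem}

\begin{proof}
If $E'$ is obtained by cutting, its map $\iota$ is the composite $\rH^1_c(E')\to\rH^1_c(E)\to\rH^1(E)\to\rH^1(E')$. Descent does not change cohomology.

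For fission, we have $L_+^{<0}\subset L^{<0}\subset L^{\le0}\subset L_+^{\le0}$, so the map $\iota$ of $E_+$ factors through that of $E$. On the circle over $0$, the quotients of the last three sheaves by the first are $A^{<0}\subset A^{\le0}\subset A$. A local system on an annulus, extended by zero over exactly one boundary circle, is acyclic. Hence the map $\iota$ of $E_-$ is the composite
\[
\rH^0(S^1,A/A^{<0})\to\rH^1(S^1,A^{<0})\to\rH^1(S^1,A^{\le0}).
\]
By naturality of connecting maps, it factors through $\rH^1(L^{<0})\to\rH^1(L^{\le0})$.

Finally, cut around each irregular point, and cut the remainder into pairs of pants. Apply fission repeatedly; this stops because $\dim\fg^X<\dim\fg$. Then apply descent.
\end{proof}

\subsection{Spaces of Stokes data}
Let $E$ be elementary. Its Stokes data lie in a smooth affine variety $R$ with an action of a reductive group $K$ \cite{Bo,BY1}. If $E$ is regular singular, then $R$ is a connected component of $\{(h_s)\in\Aut(\fg)^S:\prod h_s=1\}$ and $K=G$. Otherwise, $R$ is the product of the coset $M_0h_0$ with the Stokes groups, and $K=M_0$.

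A point $\rho\in R$ defines a connection $E_\rho$, and $T_\rho R/T_\rho(K\rho)=\rH^1(E_\rho)$. In the irregular case, let $a$ be a topological generator of the smallest torus whose Lie algebra contains $X$. In the regular case put $a=1$. We use the following standard facts.

\begin{enumerate}
\item[(S1)] The Galois group of $E_\rho$ is the Zariski closure of the group generated by $a$ and the components of $\rho$. The stabiliser of $\rho$ is the centraliser of this group in $G$. The orbit of $\rho$ is closed if and only if $E_\rho$ is semisimple \cite{BY2}. So the irreducible points are the stable points, and they form an open set on which $K$ acts properly. The large points also form a Zariski open set \cite[\S8]{AB}.
\item[(S2)] The ring $\bC[R]^K$ is integral over the subring generated by the traces of words in $a$ and the components of $\rho$. Indeed, $K$ is the centraliser of $a$ in $G$, so $R\git K$ is closed in $\Aut(\fg)^n\git G$ for a suitable $n$. The latter is finite over $\GL(\fg)^n\git\GL(\fg)$ \cite{Vi,Mar}.
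\item[(S3)] The map $\Phi:R\times\prod M_s\to\prod M_sh_s$ sending $(\rho,(g_s))$ to $(g_sh_s(\rho)g_s^{-1})$ is smooth wherever $\rho$ is irreducible. This follows from \eqref{eq:les}.
\end{enumerate}

\begin{lem}\label{l:finite}
Fix $\fg$, $S$, and the formal types of the underlying flat vector bundle. Then there are only finitely many rigid elementary connections.
\end{lem}

\begin{proof}
The eigenvalues of $\ad X$ are fixed, so finitely many spaces $R$ occur. By Richardson's tangent space argument, a conjugacy class of $\GL(\fg)$ meets $M_sh_s$ in finitely many $M_s$-classes. In the subvariety of $R$ where these classes are fixed, each rigid orbit is open by \eqref{eq:les}.
\end{proof}

\subsection{Limits of rigid connections}
For $\rho\in R$, let $\tau$ be a point of the closed orbit in $\overline{K\rho}$. Let $\fl$ be the Lie algebra of the Galois group of $E_\tau$. The \emph{core} of $E_\rho$ is the subconnection of $E_\tau$ with fibre $[\fl,\fl]$. It is large and elementary. It is zero exactly when the Galois group of $E_\tau$ is virtually abelian.

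\begin{lem}\label{l:limit}
Let $\tau\in R$ have closed orbit and stabiliser $H$. Suppose its image in $R\git K$ lies in the closure of the image of the rigid points. Then $E_\tau^H$ is rigid. In particular, the core of $E_\tau$ is rigid.
\end{lem}

\begin{proof}
For $f\in\bC[R]^K$ we have $df_\rho\in\rH^1(E_\rho)^*=\rH^1_c(E_\rho)$. Put $\{f,g\}(\rho)=dg_\rho(\iota\,df_\rho)$. This is the usual Poisson bracket \cite{Bo,BY1}. It is a regular function, because $\iota$ is induced by a map of finite complexes depending algebraically on $\rho$. It is $K$-invariant and vanishes at rigid points, so it vanishes at $\tau$.

By Luna's slice theorem, the forms $df_\tau$ span all $H$-invariant linear forms on $\rH^1(E_\tau)$. Hence $\iota$ vanishes on $\rH^1_c(E_\tau)^H=\rH^1_c(E_\tau^H)$. Since $\fl\subset\fg^H$, the core is a direct summand of $E_\tau^H$.
\end{proof}

The same proof applies to local systems with values in any reductive group, with $H$ the centraliser of the monodromy in that group.

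\section{Loops of variations of Hodge structure}\label{s:hodge}

\subsection{Recollections on Hodge theory}
Assume $|S|\ge3$. A \emph{variation} is a polarised complex variation of Hodge structure $V$ of weight zero on $U$. We write $F^\bullet$ for its Hodge filtration, $\Psi$ for its flat Hermitian form, and $\theta$ for its Higgs field. A sequence of variations \emph{converges} if the monodromy representations and the forms $\Psi$ converge, and the period maps converge locally uniformly.

The eigenvalues of a local monodromy $T_s$ have the form $e^{-2\pi ib}$ with $b\in\bR$. We call these numbers $b$ the \emph{exponents}. Let $V^c$ be the Deligne extension whose residues have eigenvalues in $[c,c+1)$. Let $\gr_s^b$ be the stalk of $V^b/V^{>b}$ at $s$.

\begin{enumerate}
\item[(H1)] The Hodge norm of $\theta$, measured with the Poincar\'e metric of $U$, is bounded in terms of the rank. Hence a sequence of variations with the same polarised Hodge structure at a base point has a convergent subsequence. Also, the trace of a given loop is bounded in terms of the rank. An irreducible local system underlies at most one variation, up to shifting the indices and scaling $\Psi$ \cite{De,SS}.
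\item[(H2)] Each $F^p$ extends to a subbundle $F^p\cap V^c$ of $V^c$. Identify $\gr_s^b$ with a generalised eigenspace of $T_s$, and let $N$ be the nilpotent part of the residue on it. The induced filtration $F$, the filtration $\bar F^q=(F^{1-q})^\perp$, and the monodromy filtration $\Lambda_\bullet$ of $N$ form a mixed Hodge structure \cite{SS}.
\item[(H3)] For any $c$, put $d^p(c)=\deg(F^p\cap V^c)$. The parabolic degree
\begin{equation}\label{eq:pardeg}
e^p=d^p(c)+\sum_{s}\sum_{c\le b<c+1}b\,\dim F^p\gr_s^b=\int_{-1}^0d^p(x)\,dx
\end{equation}
is a universal constant times the squared $L^2$-norm of $\theta:\gr_F^p\to\gr_F^{p-1}\otimes\,\Omega^1$ \cite[\S6]{Si1}.
\end{enumerate}

For rigid $\GL_n$-local systems, these degrees were computed through middle convolution in \cite{DS}. We study instead how they vary in an arbitrary family.

\subsection{An inequality}
Let $W=\gr^b_s$ be as in (H2), with indices shifted so that $F^0=W$. For a subspace $A\subset W$, put $\deg_FA=\sum_pp\dim\gr_F^pA$. This is upper semicontinuous in the pair $(A,F)$. Put
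\[
\delta(A)=\deg_FA+\deg_FA^\perp-\deg_FW.
\]

\begin{lem}\label{l:ineq}
If $A$ is $N$-stable, then $\delta(A)\le0$. If $W=A_0\supset\dots\supset A_l=0$ are $N$-stable and $\delta(A_j)=0$ for all $j$, then
\[
\dim\ker N=\sum_j\dim\ker(N\mid A_j/A_{j+1}).
\]
\end{lem}

\begin{proof}
We have $\dim(A^\perp\cap F^p)=\dim F^p-\dim A+\dim(A\cap\bar F^{1-p})$. Summing over $p\ge1$ gives $\delta(A)=\deg_FA+\deg_{\bar F}A$.

Replacing $A$ by the subspace $\gr^\Lambda A\subset\gr^\Lambda W$ can only increase both degrees. In $\gr^\Lambda_\ell W$ we have $F^p\cap\bar F^{\ell+1-p}=0$. So any subspace $B$ of it satisfies $\deg_FB+\deg_{\bar F}B\le\ell\dim B$. Therefore
\[
\delta(A)\le\sum_\ell\ell\dim\gr_\ell^\Lambda A\le0.
\]
The second inequality holds because $N^\ell:\gr^\Lambda_\ell A\to\gr^\Lambda_{-\ell}A$ is injective for $\ell\ge0$.

If $\delta(A_j)=0$ for all $j$, these maps are bijective for each $A_j$, hence for each $A_j/A_{j+1}$. So $\Lambda$ induces the monodromy filtration on each quotient. For a monodromy filtration, $\dim\ker N=\dim\gr_0+\dim\gr_1$, and the right side is additive.
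\end{proof}

\subsection{Concavity}

\begin{prop}\label{p:loop}
Let $V_t$, $t\in\bR$, be variations of the same rank on $U$, periodic in $t$ up to isomorphism. Suppose that near each $t_0$ the base fibres can be identified so that the following hold.
\begin{enumerate}
\item[(i)] The variation $V_t$ is continuous in $t$.
\item[(ii)] At each $s$, the exponents are functions $b+k(t-t_0)$ with $k\in\bZ$.
\item[(iii)] Fix $s$ and $b$. For $t\ne t_0$, let $W_k(t)$ be the generalised eigenspace of $T_s$ with exponent $b+k(t-t_0)$. Then each $A_j(t)=\bigoplus_{k\ge j}W_k(t)$ has a two-sided limit $A_j$ as $t\to t_0$.
\end{enumerate}
If $\rk(T_s-1)$ is independent of $t$ for some $s$, then so are the exponents at $s$.
\end{prop}

\begin{proof}
Shift the indices so that $F^0=V_t$, and put $e(t)=\sum_{p\ge1}e^p(t)$. The Poincar\'e area of $U$ is finite. By (H1), (H3) and dominated convergence, each $e^p$ is continuous. We study $e$ near a point $t_0$, which we take to be $0$.

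\emph{Step 1: the Hodge bundles converge at the punctures.} Suppose $c$ is not an exponent of $V_0$. Write $T_s=\exp(-2\pi iR_t)$, where $R_t$ has eigenvalues in $[c,c+1)$. Then $R_t$ is continuous near $t=0$. Let $z$ be a coordinate at $s$. The sections $z^{R_t}v$, with $v$ running over a flat basis, frame $V_t^c$ on a small closed disc around $s$. In this frame, $F^p_t$ gives a holomorphic Pl\"ucker map $f_{s,t}$ from the disc to a projective space.

Choose metrics on the bundles $V^c_t$, varying continuously with $t$, for which these frames are orthonormal. By the Chern--Weil formula, $d^p_t(c)$ is an integral over the complement of the discs, minus the areas of the maps $f_{s,t}$. The first term is continuous in $t$.

Take the discs so small that the image of $f_{s,0}$ misses some hyperplane. By the argument principle, the area of $f_{s,t}$ is a boundary integral plus the number $\nu_{s,t}$ of intersections with that hyperplane. The boundary integral is continuous in $t$. Since degrees are integers, for small $t$ we get
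\[
d^p_t(c)=d^p_0(c)-\sum_s\nu_{s,t}\le d_0^p(c).
\]

The functions $d^p_t$ are monotone, and they are constant between consecutive exponents. A strict inequality would therefore persist on an interval of values of $c$ whose length is bounded below. If it occurred for arbitrarily small $t$, the integral in \eqref{eq:pardeg} would contradict the continuity of $e^p$. So for small $t$ we have $d_t^p(c)=d_0^p(c)$ and $\nu_{s,t}=0$. By the maximum principle, $f_{s,t}\to f_{s,0}$ on the whole disc, and in particular at $s$.

\emph{Step 2: the slopes of $e$.} Let $b$ be an exponent of $V_0$ at $s$, and let $\epsilon>0$ be small. The stalk of $V_t^{b-\epsilon}/V_t^{b+\epsilon}$ at $s$ is $W(t)=\bigoplus_kW_k(t)$. Let $F_t$ denote the filtration induced on it.

By Step 1, $\dim F^p_tW(t)$ is lower semicontinuous at $t=0$. Its sum over $s$ is $d_t^p(b-\epsilon)-d_t^p(b+\epsilon)$, which is constant. So each of these dimensions is constant, and $(W(t),F_t)$ converges to $(W,F)=(\gr^b_sV_0,F)$.

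By \eqref{eq:pardeg}, we have $e(t)-e(0)=t\,\kappa(t)$ for an integer $\kappa(t)$. It is the sum, over $s$ and over $b$ modulo $\bZ$, of the numbers $\sum_kk\deg_F\gr_s^{b+kt}$. Choose $k_0$ and $k_1$ with $k_0\le k\le k_1$ for all $k$ that occur.

For $t>0$, the Deligne filtration of $W(t)$ consists of the subspaces $A_j(t)$. For $t<0$ the order of the exponents is reversed, and it consists of the subspaces $\bigoplus_{k<j}W_k(t)=A_j(t)^\perp$. So the contribution of $(s,b)$ to $\kappa(t)$ is
\[
k_0\deg_FW+\sum_{k_0<j\le k_1}
\begin{cases}
\deg_{F_t}A_j(t)&\text{if }t>0,\\
\deg_FW-\deg_{F_t}A_j(t)^\perp&\text{if }t<0.
\end{cases}
\]
The limits $A_j$ are $N$-stable. By (iii), semicontinuity and Lemma \ref{l:ineq}, for all small $t'<0<t$ we have
\begin{equation}\label{eq:concave}
\kappa(t)-\kappa(t')\le\sum_{s,b,j}\delta(A_j)\le0.
\end{equation}

\emph{Step 3: conclusion.} The function $e$ is continuous and periodic, so it has a minimum. At a minimum, $\kappa(t)\ge0\ge\kappa(t')$, and \eqref{eq:concave} shows that $e$ is constant nearby. The set of minima is thus open and closed, so $e$ is constant. By \eqref{eq:concave}, every $\delta(A_j)$ vanishes, at every $t_0$.

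Suppose an exponent at $s$ moves. Choose $t_0$ where it is an integer, and take $b=0$. On $A_0/A_1$, the monodromy is a limit of the monodromy on $W_0(t)$. So $\dim\ker(N\mid A_0/A_1)\ge\dim\ker(T_s(t)-1)$ for $t\neq t_0$ near $t_0$. Some other quotient $A_j/A_{j+1}$ is nonzero, and $N$ has a nonzero kernel on it. Lemma \ref{l:ineq} gives $\dim\ker(T_s(t_0)-1)>\dim\ker(T_s(t)-1)$. Hence $\rk(T_s-1)$ is not constant.
\end{proof}

\subsection{Hodge structures on rigid connections}
We say that a flat vector bundle has \emph{real exponents} if all eigenvalues of its formal monodromies have modulus one. We need the following part of non-abelian Hodge theory \cite{Si1,Si2,Mo}.

\begin{enumerate}
\item[(H4)] A semisimple flat bundle $E$ with real exponents has a canonical harmonic metric, unique up to flat automorphisms and compatible with tensor operations and finite pullbacks. The Hodge metric of a variation is such a metric. If $E$ is a bundle of semisimple Lie algebras, the metric can be chosen to come from compact real forms of the fibres.

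Multiplying the Higgs field by $\zeta\in S^1$ defines a tensor equivalence $E\mapsto\zeta\cdot E$, and an action of $S^1$ on isomorphism classes. It multiplies exponential factors by $\zeta$ and preserves the Jordan forms of the formal monodromies. An irreducible local system fixed by this action underlies a variation.
\end{enumerate}

The next two lemmas adapt Simpson's argument that rigid local systems are variations.

\subsubsection{Regular singularities}
\begin{lem}\label{l:tame}
Let $E$ be regular singular, irreducible and rigid, with real exponents. Then $E$ underlies a canonical variation. It depends continuously on the point of $R$, among points with these properties.
\end{lem}

\begin{proof}
Since $E$ has no flat sections, it has no flat derivations. So the harmonic metric coming from compact forms is unique. Each $\zeta\cdot E$ is irreducible, and it is rigid by \eqref{eq:index}. By Lemma \ref{l:finite}, the $S^1$-orbit of $E$ is finite. Since $S^1$ is divisible, the orbit is a point.

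Consider the unitary Lie algebra automorphisms that are parallel for the metric connection and multiply $\theta$ by a scalar. They form a compact Lie group, which we have just seen surjects onto $S^1$. Differentiating gives a self-adjoint parallel section $\mu$ of $E$ with $[\mu,\theta]=-\theta$. It is unique, because the difference of two such sections is flat. Declare the eigenspaces of $\ad\mu$ with eigenvalue in $[p,p+1)$ to have Hodge degree $p$. This defines a variation.

Each maximal string $\lambda,\lambda+1,\dots,\lambda+l$ of eigenvalues gives a flat direct summand of $E$, with projector $\pi$. The linear form $Y\mapsto\tr(\pi\ad Y)$ is flat, hence zero. So $\ad\mu$ has trace zero on each string. This leaves finitely many possibilities for the conjugacy class of $\mu$.

Now let $\rho_n\to\rho$. After passing to a subsequence, choose $g_n\in G$ so that all $g_n\rho_n$ have the same compact form and the same $\mu$ at the base point. By (H1), a further subsequence converges, together with its metric and its section $\mu$. The limit has the same image in $R\git K$ as $\rho$, so it is stable. By properness, a subsequence of $(g_n)$ converges. Thus the data of $\rho_n$ converge along a subsequence to data of the same kind for $\rho$. Uniqueness gives continuity.
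\end{proof}

\subsubsection{Slope $1/m$}\label{ss:fourier}
Let $E_\rho$ be large and pure of slope $1/m$. Pull it back along $z=y^{-m}$. The irreducible summands $E_i$ of the resulting flat vector bundle correspond to the orbits of $h_0^m$ on the simple ideals of $\fg$. Their fibres $\fg_i$ do not depend on $\rho\in R$. Write $\fg_i=\bigoplus_{x\in\Sigma}\fg_{i,x}$ for the eigenspace decomposition of $\ad X$, with projectors $\pi_x$.

The intermediate extension of $E_i$ to the $y$-line is simple, is regular at $0$, and has linear exponential factors at infinity. It is therefore the Fourier transform of the intermediate extension of an irreducible local system $V_i$ on $\bC-\Sigma$. Up to conventions of sign and orientation, $V_i$ has the following description \cite{Mal,DHMS}.

\begin{enumerate}
\item[(F1)] Let $B_i\in\End(\fg_i)$ be the difference of the two triangular Stokes matrices of $E_i$, with the formal monodromy absorbed into one of them. Then $V_i$ has fibre $\operatorname{im}B_i$, and its monodromy at $x\in\Sigma$ is $T_x=1-B_i\pi_x$.
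\item[(F2)] The restriction of $T_x$ to $\operatorname{im}(T_x-1)$ is conjugate to $h_0^m\mid\fg_{i,x}$. The rank of $V_i$ is $\rk(h_\infty^m-1\mid\fg_i)$. The eigenvalues of its monodromy at infinity are among those of $h_\infty^m$.
\item[(F3)] Suppose the exponents are real. Then $\zeta\cdot V_i$ corresponds in the same way to the pullback of $\zeta\cdot E_i$ under the rotation of $y$ that restores the exponential factors.
\end{enumerate}

Statement (F3) is the restriction to $|\lambda|=1$ of the following theorem of Sabbah. The Fourier transform, with kernel $e^{-xy/\lambda}$, of a polarised regular twistor $\mathcal D$-module is a polarised wild twistor $\mathcal D$-module \cite[Theorem 1]{Sa1}, \cite[Theorem A.1]{Sa2}.

\begin{lem}\label{l:wild}
If $E_\rho$ is moreover rigid with real exponents, then each $V_i$ underlies a variation.
\end{lem}

\begin{proof}
Let $\varphi\in\bR$ act by $E\mapsto e^{i\varphi}\cdot E$, followed by the rotation of $z$ through the angle $\pm m\varphi$ that restores the exponential factors. By \eqref{eq:index} and Lemma \ref{l:finite}, the orbit of $E_\rho$ is finite. Hence so is the orbit of each $E_i$ under the corresponding action on the $y$-line. Since $\bR$ is divisible, $E_i$ is fixed. By (F3), $V_i$ is fixed by $S^1$, and (H4) applies.
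\end{proof}

\subsubsection{Boundedness}
Let $R^\circ\subset R$ be the irreducible locus in the regular singular case, and the large locus in the irregular case.

\begin{lem}\label{l:bounded}
The rigid points of $R^\circ$ with real exponents have bounded image in $R\git K$.
\end{lem}

\begin{proof}
In the regular singular case, this follows from Lemma \ref{l:tame}, (H1) and (S2).

In the irregular case, Lemma \ref{l:wild}, (H1) and (F1) bound each trace $\tr(B_i\pi_{x_1}\cdots B_i\pi_{x_l})$. These traces generate the polynomial invariants of $B_i$ under $\prod_x\GL(\fg_{i,x})$ \cite{LP}. The blocks of the formal monodromy have determinants of modulus one. Hence the trace of any given word in the Stokes data of the pullback and elements of the exponential torus is bounded.

If $w$ is a word as in (S2), then every power of $w^m$ is such a word. So the eigenvalues of $w$ are bounded, and (S2) applies.
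\end{proof}

\section{Reduction}\label{s:red}

\subsection{Main theorem}
Write the Jordan decomposition of a formal monodromy as $h_s=\sigma_s\exp(N_s)$, with $N_s\in\fm_s^{\sigma_s}$.

\begin{defe}
The element $h_s$ is \emph{uninduced} if $\fm_s^{\sigma_s}$ is semisimple and the orbit of $N_s$ in it is not induced from a proper Levi subalgebra. Otherwise it is \emph{induced}.
\end{defe}

Uninduced classes are usually called rigid, following Lusztig and Spaltenstein. We avoid a second use of that word.

\begin{defe}
A nonzero large rigid connection is \emph{cuspidal} if either
\begin{enumerate}
\item[(I)] it is regular singular, $|S|=3$, and every $h_s$ is uninduced; or
\item[(II)] it is pure of slope $1/m$, and $h_0$ is uninduced.
\end{enumerate}
\end{defe}

Let $E$ be elementary, irreducible and rigid. The \emph{family} of $E$ is the connected component containing $E$ of the set of irreducible rigid points of $R\git K$. We say that $E$ \emph{specialises} to a semisimple connection $E_\tau$ if the image of $\tau$ lies in the closure of this family.

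\begin{thm}\label{t:spec}
Let $E$ be a rigid connection.
\begin{enumerate}
\item[(a)] Suppose $E$ is regular singular and irreducible, and some $h_s$ is induced. Then $E$ specialises to a connection whose Galois group centralises a nontrivial torus of $G$.
\item[(b)] Suppose $E$ is large and pure of slope $1/m$, and $h_0$ is induced. Then $E$ specialises to a connection that is not large.
\end{enumerate}
In both cases the core of the limit is rigid, and its rank is less than $\dim\fg$.
\end{thm}

\begin{thm}\label{t:main}
Every rigid connection on an open subset of $\bP^1$ can be reduced to finitely many connections, each cuspidal or zero, by a finite sequence of the following operations: cutting, fission, descent, passage to the core, and passage to the core of a specialisation. Each operation preserves rigidity. For each $\fg$, there are only finitely many cuspidal connections of kind \textup{(I)} on $\bP^1-\{0,1,\infty\}$.
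\end{thm}

\begin{proof}[Proof of Theorem \ref{t:main}, given Theorem \ref{t:spec}]
The operations preserve rigidity by Lemmas \ref{l:cut} and \ref{l:limit}. By Lemma \ref{l:cut}, we may assume that $E$ is elementary, with $|S|\le3$. Replace $E$ by its core. If it is nonzero and regular singular, then $|S|=3$, since otherwise its monodromy would be abelian. If it is neither zero nor cuspidal, Theorem \ref{t:spec} lowers its rank. We conclude by induction.

There are finitely many classes of semisimple $\sigma\in\Aut(\fg)$ with $\fg^\sigma$ semisimple, hence finitely many uninduced classes. The last assertion now follows from Lemma \ref{l:finite}.
\end{proof}

\begin{rem}
Regularity cannot be dropped from (a). If the formal type at $0$ is that of the Frenkel--Gross connection, then every point of $R$ is irreducible, although the exponents at $\infty$ move freely.

More generally, suppose that $M_0$ is a torus. Then $h_0$ is uninduced exactly when it is elliptic. So the toral cuspidal connections of kind (II) have the irregular formal types of $\theta$-connections. Descent takes the rigid Coxeter connections of \cite{KS} to connections of slope $1/h$.
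\end{rem}

\subsection{Proof of Theorem \ref{t:spec}}
Let $s_0$ be the point at which the formal monodromy is assumed to be induced. By \eqref{eq:index} and semicontinuity, the rigid points form a closed subset of $R^\circ$. Let $\cY$ be the connected component containing $E$ of their image in $R\git K$.

It suffices to show that $\cY$ is not closed in $R\git K$. Indeed, a boundary point is then represented by a semisimple $\tau\notin R^\circ$. In case (b), $E_\tau$ is not large. In case (a), the stabiliser of $\tau$ is reductive of positive dimension, so it contains a nontrivial torus. The assertion about the core is Lemma \ref{l:limit}.

We therefore assume that $\cY$ is closed and derive a contradiction. Let $Z_s\subset M_s$ be the torus whose Lie algebra is the centre of $\fm_s^{\sigma_s}$. It commutes with $h_s$ and acts trivially on $\fm_s^{h_s}$.

\subsubsection{Producing a parameter}
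We may assume $Z_{s_0}\ne1$. Otherwise $N=N_{s_0}$ is an induced nilpotent element. It is then a limit of non-nilpotent elements $Y\in\fm_{s_0}^{\sigma_{s_0}}$ whose centralisers have the same dimension as that of $N$ \cite{Bor}.

By (S3), there are points of $R^\circ$ near $E$ with class $\sigma_{s_0}\exp(Y)$ at $s_0$ and unchanged classes elsewhere. They are rigid by \eqref{eq:index}, so they lie over $\cY$. For such a point, the Lie algebra of $Z_{s_0}$ contains the semisimple part of $Y$. Replace $E$ by one of them.

\subsubsection{Making the exponents real}
Restrict $\Phi$ to $R^\circ\times\prod M_s$. Take the connected component through $(E,1)$ of the preimage of $\prod Z_sh_s$. For $g\in Z_s$ we have $\fm_s^{gh_s}\supset\fm_s^{h_s}$. The left side of \eqref{eq:index} is nonnegative, so equality holds on this component, and all its points are rigid. Thus the component lies over $\cY$. By (S3), its image in $\prod Z_s$ is Zariski open.

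The positive factor in the polar decomposition of $\sigma_s$ lies in $Z_s$. So the elements $g\in Z_s$ for which $gh_s$ has eigenvalues of modulus one form a translate of the maximal compact subgroup of $Z_s$. This set is Zariski dense. We may therefore assume that $E$ has real exponents. We keep the tori $Z_s$, which still commute with $h_s$ and act trivially on $\fm_s^{h_s}$.

\subsubsection{Constructing a loop}
Choose a nontrivial cocharacter $\xi:\Gm\to Z_{s_0}$. By (S3), there are a smooth connected affine curve $C$, a nonconstant function $w:C\to\Gm$, and a map $C\to R^\circ$ passing through $E$, with the following property. The class at $s_0$ is that of $\xi(w)h_{s_0}$, and the other classes are those of $E$. As before, all these points are rigid, so $C$ maps to $\cY$.

Extend $w$ to a finite map $\bar C\to\bP^1$ from the smooth completion. Lift the unit circle repeatedly, starting from a point of $w^{-1}(1)$. Since this fibre is finite, some point of it recurs. We obtain a periodic continuous path $t\mapsto c_t\in\bar C$ with $w(c_t)=e^{2\pi it}$.

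When $c_t\in C$, the corresponding connection has real exponents. By Lemma \ref{l:bounded}, the map $C\to R\git K$ is bounded along the path. So it has no pole at the finitely many points $c_t\notin C$. It extends over them, and its values there lie in $\cY$ because $\cY$ is closed.

Points of $\cY$ are stable orbits. Hence, for each $t_0$, the map lifts holomorphically to $R^\circ$ on a disc $\Delta$, after a ramified cover of a neighbourhood of $c_{t_0}$. The path lifts to $\Delta$ as well.

At the centre of $\Delta$, each $\dim\fm_s^{h_s}$ can only increase, and their sum is fixed by \eqref{eq:index}. So each is constant. In particular, for $s\ne s_0$, the class of $h_s$ does not degenerate, and is constant along the whole path.

\subsubsection{Case (a)}
Let $V_t$ be the variation that Lemma \ref{l:tame} attaches to the connection at $c_t$. It is periodic and continuous. Its local monodromies are holomorphic on $\Delta$, and their eigenvalues are constant multiples of powers of $w$. This gives condition (ii) of Proposition \ref{p:loop}.

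Away from the centre of $\Delta$, each $A_j$ is the kernel of a holomorphic matrix. It therefore extends over the centre as a map to a Grassmannian, which gives condition (iii).

The rank of $T_{s_0}-1$ is constant, as shown above. The exponents at $s_0$ are not constant, because $\xi$ acts nontrivially on $\fg$. This contradicts Proposition \ref{p:loop}.

\subsubsection{Case (b)}
In the notation of \S\ref{ss:fourier}, choose $i$ and $x$ such that $\xi$ acts nontrivially on $\fg_{i,x}$. Let $V_t$ be the irreducible local system $V_i$ attached to the connection at $c_t$. Its rank is constant by (F2), since the class of $h_\infty$ is constant. By (F1), it varies holomorphically on $\Delta$. Conditions (ii) and (iii) follow from (F2), as in case (a).

By Lemma \ref{l:wild}, $V_t$ underlies a variation. Normalise it so that $V_t=F^0\ne F^1$ and $|\det\Psi|=1$ in a holomorphic frame over $\Delta$. It is then unique. Irreducibility excludes gaps in its Hodge degrees, so there are finitely many possible Hodge numbers. The last paragraph of the proof of Lemma \ref{l:tame}, with the projective linear group in place of $G$, shows that $V_t$ is continuous.

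By (F2), $\rk(T_x-1)=\dim\fg_{i,x}$ is constant, while the eigenvalues of $T_x$ include those of $\xi(w)^mh_0^m$ on $\fg_{i,x}$. These are not constant. This again contradicts Proposition \ref{p:loop}. \qed

\subsection{Classical groups}
Call an irreducible local system $V$ \emph{classically rigid} if it is rigid for $\GL(V)$, or for the group $\Or(V)$ or $\SP(V)$ of an invariant form. Let $\MC_{-1}$ denote middle convolution with the quadratic character.

\begin{thm}\label{t:classical}
Let $V$ be classically rigid of rank $n\ge2$ on $\bP^1-\{0,1,\infty\}$. Then at least one of the following holds.
\begin{enumerate}
\item $V$ specialises to a reducible local system whose constituents are classically rigid.
\item There is a rank one local system $L$ with $L^{\otimes2}$ trivial such that $\MC_{-1}(V\otimes L)$ is classically rigid of rank less than $n$.
\end{enumerate}
Consequently, these operations and cutting reduce every classically rigid local system, with any number of punctures, to rank one.
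\end{thm}

Let $\tau$ be a semisimple limit of rigid local systems for a classical group, with centraliser $H$. For each constituent $V'$ of $\tau$, the $H$-invariants in the adjoint representation contain either $\End(V')$ or the Lie algebra of an invariant form on $V'$. So the constituents are classically rigid by Lemma \ref{l:limit}. This also applies to the pieces obtained by cutting, and so the last sentence of the theorem follows from the rest.

An irreducible local system of rank two on three punctures is rigid for $\GL_2$, so we may disregard $\Or_2$. For $\GL_n$, twist to make the determinant trivial. In all remaining cases, the group is a finite cover of a union of components of $\Aut(\fg)$. If some local monodromy is induced, Theorem \ref{t:spec}(a) then gives (1). This settles $\GL_n$, where only scalars are uninduced.

Assume now that $V$ is orthogonal or symplectic, and that all three local monodromies $T_s$ are uninduced. Their eigenvalues are then $\pm1$. For each eigenvalue, let $c_1,c_2,\dots$ be the column lengths of the Jordan partition. By \cite[Theorem 7.3.5]{CM}, the nonzero $c_j$ decrease strictly. In the symplectic case, $c_1-c_2$ is even.

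Let $u_s$ be the length of the longest column of $T_s$. Summing over the columns of both eigenvalues, put
\[
\alpha_s=\sum_jc_j(u_s-c_j),\qquad\beta_s=2\sum_{j\text{ even}}c_j,\qquad u=\sum_su_s.
\]
Then $T_s$ has $n-\beta_s$ Jordan blocks of odd size. Its centraliser has dimension $\frac12\big(nu_s-\alpha_s\mp(n-\beta_s)\big)$, with the upper sign in the orthogonal case. Rigidity says that these three dimensions add up to $\frac12n(n\mp1)$. Equivalently,
\begin{equation}\label{eq:classical}
n(u-n)=\sum_s(\alpha_s\mp\beta_s)\pm2n.
\end{equation}
We claim that $u>n$. Suppose instead that $u\le n$.

\subsubsection{The symplectic case}
We have $c_2\le u_s-2$, and $c_j\le u_s-3$ for $j\ge3$, whenever these columns are nonzero. Hence
\[
\alpha_s+\beta_s\ge3\sum_{j\ge2}c_j\ge3(n-2u_s).
\]
The right side of \eqref{eq:classical} is therefore at least $7n-6u>0$, while the left side is at most $0$. This is a contradiction.

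\subsubsection{The orthogonal case}
Omit one longest column of $T_s$. The number $\alpha_s-\beta_s+n-u_s$ is a sum over the remaining columns. A column of odd index contributes $c_j(u_s-c_j+1)>0$, and one of even index contributes $c_j(u_s-c_j-1)\ge0$.

So this number is nonnegative. It vanishes only if $T_s$ has a single eigenvalue, with columns $(u_s)$ or $(u_s,u_s-1)$, and in that case $u_s>n/2$. By \eqref{eq:classical}, the sum of the three numbers is $(n-1)(u-n)\le0$. Hence all three vanish, and $u>3n/2$. This is a contradiction.

\subsubsection{The convolution}
Choose signs $\varepsilon_s$ with $\dim\ker(T_s-\varepsilon_s)=u_s$. If their product were $1$, a quadratic twist of $V$ would have an intermediate extension of Euler characteristic $u-n>0$. This is impossible for an irreducible local system of rank at least two. So after a quadratic twist we may assume that $\varepsilon_0=\varepsilon_1=1$ and $\varepsilon_\infty=-1$.

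We use the following properties of $V'=\MC_{-1}(V)$ \cite[Chapters 3 and 6]{Ka}, \cite[\S5]{DR}. It is irreducible of rank $n'=2n-u<n$. It is symplectic if $V$ is orthogonal, and conversely. Writing $\chi$ for the Euler characteristic of the intermediate extension, we have $\chi(\End V')=\chi(\End V)$. At $s$, blocks with eigenvalue $\varepsilon_s$ shrink by one, blocks with eigenvalue $-\varepsilon_s$ grow by one, and both change sign. The remaining blocks have size one and eigenvalue $\varepsilon_s$.

Counting odd blocks gives $\beta_s+\beta_s'=2(n-u_s)$. Hence
\[
\chi(\Sym^2V)-\chi(\wedge^2V)=2n-\sum\beta_s=\sum\beta'_s-2n'=\chi(\wedge^2V')-\chi(\Sym^2V').
\]
It follows that $\chi(\wedge^2V)=\chi(\Sym^2V')$ and $\chi(\Sym^2V)=\chi(\wedge^2V')$. Thus $V'$ is classically rigid, which proves Theorem \ref{t:classical}. \qed

\subsection{Exceptional groups}
By \eqref{eq:index}, a cuspidal connection of kind (I) requires three uninduced classes whose dimensions add up to $2\dim\fg$. The dimensions can be read from the extended Dynkin diagram and the list of rigid nilpotent orbits \cite{Sp}.

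In $G_2$ they are $0$, $6$ and $8$, and no three of these add up to $28$. In the adjoint group of type $E_6$ they are $0$, $22$, $40$ and $54$, and no three add up to $156$. Hence every irreducible rigid local system on three punctures for these two groups specialises into a proper Levi subgroup.

For $F_4$, $E_7$, $E_8$, and disconnected groups, there are finitely many numerical candidates. We have not determined which of them occur.

\subsection{Reversing a specialisation}\label{ss:reverse}
We finish with the simplest case in which a rigid connection can be recovered from its limit. Let $(\cdot,\cdot)$ be the Killing form.

\begin{prop}
Let $\tau=(h_s)$ be regular singular and semisimple, with all $h_s$ semisimple. Suppose that the identity component of its stabiliser is $\Gm$, with Lie algebra $\bC\nu$. Suppose also that $\rH^1(\bP^1,j_{!*}E_\tau)$ has dimension two, and that $\Gm$ acts nontrivially on it.

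Let $x_s\in\operatorname{Lie}Z_s$ be small, with $\eta(x):=\sum_s(x_s,\nu)\ne0$. Then there is exactly one semisimple connection near $E_\tau$ whose local monodromies are conjugate to the elements $\exp(x_s)h_s$. It is irreducible and rigid.
\end{prop}

\begin{proof}
We solve the equation $\prod_sg_s\exp(x_s)h_sg_s^{-1}=1$ near $\tau$. At $x=0$, its linearisation in the conjugacy classes has cokernel $\bC\nu$. Its kernel modulo conjugation is $\rH^1(\bP^1,j_{!*}E_\tau)$, which has coordinates $p,q$ of opposite nonzero weights.

A slice and the equivariant implicit function theorem reduce the problem to one invariant equation $\phi(pq,x)=0$. Here $\phi$ is the pairing of $\nu$ with the logarithm of the product. The quadratic part of $\phi$ in $(p,q)$ is given by the cup product, which is nondegenerate. When $p=q=0$, the tuple centralises $\nu$, so $\phi(0,x)=\eta(x)$.

The equation therefore says that $pq$ is a unit times $\eta(x)$. For $\eta(x)\ne0$, its solutions form a single closed $\Gm$-orbit with finite stabiliser. The corresponding connection is irreducible by the slice theorem, and rigid by \eqref{eq:index}.
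\end{proof}

\end{document}
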